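\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Blowup for defocusing NLS]{Blowup for the Defocusing Nonlinear Schr\"odinger Equation in Three and Higher Dimensions, with or without Rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing NLS on $\R^n$ has Schwartz solutions that blow up in finite time, for every $n\ge3$ and every sufficiently large odd power. A harmonic trap and a rotation of any frequencies may be added. Since such solutions are global when $n\le2$, the physical dimension three is the threshold for defocusing blowup. The singularity is described by a smooth radial self-similar solution on $\R^3$. We obtain its profile by a degree argument, based on a monotonicity identity for the equation that arises as the power tends to infinity.
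\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}
Consider the Cauchy problem for the defocusing nonlinear Schr\"odinger equation (NLS) with rotation on $\R^{1+n}$,
\begin{equation}\label{e:nls}
iu_t=-\frac12\Delta u+V(x)u+|u|^{p-1}u+L_\Omega u,\qquad u(0)=u_0 .
\end{equation}
Here $V=\frac12\gamma^2|x|^2$ with $\gamma\ge0$, and $L_\Omega=i\Omega(x_1\partial_{x_2}-x_2\partial_{x_1})$ with $\Omega\in\R$. Equations of this type describe a repulsive Bose gas in a rotating trap. The choice $\Omega=\gamma=0$ gives the standard defocusing NLS.

Basharat, Hajaiej, Hu and Zheng \cite{BHHZ} located the threshold between global existence and blowup for the focusing, mass-critical version of \eqref{e:nls}. With the defocusing sign, solutions are global whenever the power is energy subcritical, see \cite[Proposition 2.1]{BHHZ}. This covers all $p$ if $n\le2$, and $p<5$ if $n=3$. For the standard equation on $\R^3$ the same holds at $p=5$ \cite{CKSTT}. Whether repulsion still prevents collapse above the energy-critical power is the global regularity problem posed by Bourgain \cite{Bo}. Our main theorem shows that it does not, already in three dimensions.

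\begin{theorem}[defocusing blowup]\label{t:blowup}
There is $p_0$ with the following property. Let $p\ge p_0$ be an odd integer, $n\ge3$ and $(\Omega,\gamma)\in\R\times[0,\infty)$. Then there exist $u_0\in\mathcal S(\R^n)$ and $0<T<\infty$ such that the solution of \eqref{e:nls} belongs to $C^\infty([0,T),\mathcal S(\R^n))$ and
\[
\lim_{t\to T}\,(T-t)^{\frac1{p-1}}\norm{u(t)}_\infty\in(0,\infty).
\]
\begin{enumerate}
\item[(a)] If $n=3$, then $u$ blows up only at the origin. With $Q$ and $\omega$ as in Theorem \ref{t:profile},
\[
(T-t)^{\frac1{p-1}+\frac{i\omega}2}\,u(t,\sqrt{T-t}\;\cdot\,)\to Q\quad\text{in }L^\infty(\R^3).
\]
\item[(b)] If $n\ge4$, then $u$ blows up exactly on the sphere $x_1=x_2=0$, $x_3^2+\dots+x_n^2=1$.
\end{enumerate}
\end{theorem}

The heart of the matter is the existence of the profile.

\begin{theorem}[self-similar profile]\label{t:profile}
Let $p$ be a sufficiently large real number and $a=2/(p-1)$. There exist $\omega>0$ and a radial, nowhere vanishing $Q\in C^\infty(\R^3)$ such that
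\begin{equation}\label{e:Q}
\Delta Q+i(x\cdot\nabla Q+aQ)-\omega Q=2|Q|^{p-1}Q .
\end{equation}
Near infinity $Q=|x|^{-a-i\omega}f(|x|^{-2})$, where $f$ is smooth up to $0$ and $f(0)\ne0$.
\end{theorem}

Let us recall what was known. Tao \cite{Tao} proved blowup for specially designed defocusing \emph{systems} with many components. For the scalar equation, the first examples are due to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, who treated $(n,p)=(5,9)$, $(6,5)$, $(8,3)$, $(9,3)$. Their solutions follow a smooth implosion of a compressible fluid, and the mechanism requires $n\ge5$. Non-radial solutions of that kind appear in \cite{CGSS}. The recent preprint \cite{OA} gives stable self-similar blowup on $\mathbb T^{12}$ for a large odd power. The use of self-similar collapse at a large power for this problem is therefore not new here. For defocusing wave equations see \cite{SWZ1,SWZ2}. To our knowledge, no blowup from smooth decaying data was known for the scalar defocusing NLS on $\R^3$ or $\R^4$, with or without trap and rotation.

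Our construction was suggested by the collapse of a spherical cavity in a nearly incompressible liquid \cite{Hu,La}, which is faster than a smooth implosion. Accordingly, $|Q|^{p-1}$ increases away from the center, peaks on a shell and then decays. No result on the Euler equations is used. As $p\to\infty$, equation \eqref{e:Q} reduces to a third order o.d.e., whose non-oscillating solutions at infinity form a two-parameter family. We must find a member that is regular at the origin. Section \ref{s:mono} gives a monotonicity identity for this family. Section \ref{s:crit} shows that the relevant solutions cannot lose their shape under deformation. Section \ref{s:profile} then computes a nonzero Brouwer degree, which persists for large finite $p$. The numerical constants in these sections involve only elementary functions and four values of explicit alternating series, and can be checked by hand.

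In Section \ref{s:blowup} we localize the self-similar solution and insert the trap and the rotation. There we solve backward from the singular time, as in \cite{Me,BW}. The passage to $n\ge4$ follows the idea of standing blowup spheres in \cite{Ra,Zw}.

\section{Preliminaries}\label{s:prelim}
\subsection{The profile equation}
In Sections \ref{s:prelim}--\ref{s:profile} we write $y=|x|$ and $s=y^2/2$. A prime denotes $d/ds$, so that $y'=1/y$. Put
\[
Q=(a/2)^{\frac1{p-1}}e^{aZ},\quad \omega=a\beta,\quad E=e^{2\Re Z},\quad G=g+ih=y^2\partial_yZ,\quad v=g/y .
\]
For radial $Q$, equation \eqref{e:Q} becomes
\begin{equation}\label{e:GE}
G'=-iG+y(\beta-i+E)-aG^2/y^3,\qquad E'=vE/s .
\end{equation}
This system also makes sense for $a=0$ and for $E\equiv0$.

\subsection{Solutions at infinity}
We call a function \emph{smooth at infinity} if it is a smooth function of $1/s$ up to $1/s=0$. The next lemma is classical.

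\begin{lemma}\label{l:infty}
Let $\Lambda$ be an invertible skew-adjoint matrix. Let $f_1,f_2$ be smooth, with $f_1=0$ when $\chi=0$. For each $\phi_0$, the system
\[
\phi'=s^{-1}f_1(s^{-1},\phi,\chi),\qquad \chi'=\Lambda\chi+s^{-1}f_2(s^{-1},\phi,\chi)
\]
has a unique solution for large $s$ that is smooth at infinity with limit $(\phi_0,0)$. It depends continuously on $\phi_0$ and on parameters, and holomorphically if the system does.
\end{lemma}
\begin{proof}
In a formal series $\sum(\phi_j,\chi_j)s^{-j}$, the second equation determines $\Lambda\chi_j$ from earlier coefficients, and the first then determines $j\phi_j$. Truncation at order $N$ leaves an error $O(s^{-N-1})$. Write the Duhamel equation from $s=\infty$ for the remainder. Since $e^{s\Lambda}$ is unitary, it has Lipschitz constant at most $K/N$ in the norm $\sup s^N|\cdot|$, where $K$ is a Lipschitz constant of $(f_1,f_2)$ near $(\phi_0,0)$. For $N>K$ this is a contraction for large $s$, locally uniformly in the parameters. By uniqueness the solution does not depend on $N$. The expansions of its derivatives follow from the equations.
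\end{proof}

Set $\Gamma=G/y$, $\chi=\Gamma+1+i\beta$ and $\phi=sE$. Then \eqref{e:GE} reads
\[
\phi'=s^{-1}\phi\,\Re\chi,\qquad \chi'=-i\chi+s^{-1}\big(\phi-\tfrac12\Gamma-\tfrac a2\Gamma^2\big).
\]
Hence for $\beta\in\R$ and $A\ge0$ there is a unique \emph{outer solution}, for which $sE$ and $G/y$ are smooth at infinity and
\begin{equation}\label{e:outer}
sE\to A,\qquad G/y\to-1-i\beta .
\end{equation}
We continue it toward smaller $s$ as long as it exists.

\subsection{The shooting map}
If the outer solution reaches $s=3$, we continue it on $(0,3]$ by the modified system
\begin{equation}\label{e:mod}
G'=-iG+y(\beta-i+E)-\Pi(aG^2/y^3),\qquad E'=\max(v,0)E/s,
\end{equation}
where $\Pi$ is the projection onto the closed unit disc. On this interval $0\le E\le E(3)$, so $G$ and $G'$ are bounded, locally uniformly in the parameters. Therefore
\[
\cG_a(\beta,A)=G(0)\in\C\simeq\R^2
\]
is continuous in $(a,\beta,A)$ on the relatively open set where it is defined. We shall find a zero of $\cG_a$ at which neither modification is active.

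\section{A monotonicity identity for the limit equation}\label{s:mono}
Until Subsection \ref{ss:proof} we take $a=0$. Then
\begin{equation}\label{e:gh}
g'=h+y(\beta+E),\qquad h'=-g-y,\qquad g''+g=\frac\beta y-y+(yE)' .
\end{equation}
For $s\ge3$ we introduce
\begin{gather*}
\eta=v+\frac12,\qquad U=-sv',\qquad M=\frac Es,\qquad m=M+\frac1{4s^2},\qquad k=1-m,\\
\theta=sk,\qquad Y=\theta\eta,\qquad F=\frac{\beta-s}2-\frac1{8s},\qquad c=\frac{35}{72}.
\end{gather*}
The letter $c$ always denotes this number. Note that $F'\le-c$ and $sM'=(v-1)M$. Substituting $g=yv$ in \eqref{e:gh} and differentiating once more gives
\begin{equation}\label{e:U}
U'=Y-F,\qquad U''+kU=q:=1+v\Big(1-M\eta+\frac1{4s^2}\Big).
\end{equation}
Define
\[
H=\tfrac12U'^2+\tfrac12kU^2-qU .
\]
Then $H\to0$ at infinity, and $H'=\frac12k'U^2-q'U$. With $\xi=-v$, so that $s\xi'=U$, this is the identity
\begin{equation}\label{e:H}
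sH'=\Big(1+\frac52\xi M+\frac1{2s^2}\Big)U^2-\Big(M\xi\big(\xi-\tfrac12\big)(1+\xi)+\frac{\xi}{2s^2}\Big)U .
\end{equation}

Recall that $v\to-1$ at infinity. Let $\mathcal K$ be the set of $(\beta,A)$, $A\ge0$, for which $v$ has a zero in $[3,\infty)$. Let $s_1$ denote the largest zero.

\begin{lemma}\label{l:mono}
Let $(\beta,A)\in\mathcal K$. Then $H(s_1)<0$ and $U(s_1)>0$. Moreover,
\begin{equation}\label{e:star}
-1\le v\le0,\qquad U'^2+kU^2-2qU<\frac m8\qquad\text{on }[s_1,\infty).
\end{equation}
\end{lemma}
\begin{proof}
Suppose $\xi$ has a maximum $\xi_*>1$ on $[s_1,\infty)$, attained at $s_*$. The function $\Phi(\xi)=\int_\xi^{\xi_*}z(z-\frac12)(1+z)\,dz$ is nonnegative on $[0,\xi_*]$. By \eqref{e:H},
\[
H_1=H-M\Phi(\xi)-\frac{\xi_*^2-\xi^2}{4s^2}\qquad\text{satisfies}\qquad sH_1'\ge U^2 .
\]
But $H_1(s_*)\ge0=H_1(\infty)$. So $\xi\equiv\xi_*$ beyond $s_*$, which is impossible. Thus $0\le\xi\le1$.

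Next let $H_2=H-M(\xi^2/4-\xi^3/5)-\xi^2/(32s^4)$. Then
\begin{align*}
sH_2'={}&M\Big[\frac52\xi U^2-\xi^2\Big(\xi-\frac1{10}\Big)U+(1+\xi)\xi^2\Big(\frac14-\frac\xi5\Big)\Big]\\
&+\Big[\Big(1+\frac1{2s^2}\Big)U^2-\Big(\frac12+\frac1{16s^2}\Big)\frac{\xi}{s^2}U+\frac{\xi^2}{8s^4}\Big].
\end{align*}
The first bracket is nonnegative, because $\xi(\xi-\frac1{10})^2\le1\le(1+\xi)(\frac52-2\xi)$. The second is a positive definite form in $(U,\xi/s^2)$. Hence $H_2<0$ on $[s_1,\infty)$. Since $\xi^2/4-\xi^3/5\le1/16$, this gives \eqref{e:star}. At $s_1$ it gives $H<0$, so $U(s_1)\ne0$. Finally, $U(s_1)\ge0$ by the definition of $s_1$.
\end{proof}

\begin{lemma}\label{l:beta}
Let $(\beta,A)\in\mathcal K$, and let $\bar s$ be the first point after $s_1$ where $\eta=1/4$. Then $F(\bar s)>0$. In particular $F>0$ on $[3,\bar s]$ and $\beta>s_1$.
\end{lemma}
\begin{proof}
Suppose $F(\bar s)\le0$. Then $-F\ge c(s-\bar s)$ for $s\ge\bar s$. Let $s_2$ be the first zero of $\eta$ after $\bar s$. There $U\ge0$ and $U'>0$. Let $s_3$ be the first zero of $U'$ after $s_2$; it exists because $U\to0$. At $s_3$ put
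\[
\zeta=-\eta\in(0,\tfrac12],\qquad U_3=U>0,\qquad J=kU_3,\qquad r=\bar s/s_3 .
\]
Since $Y=F$ at $s_3$,
\begin{equation}\label{e:kz}
k\zeta\ge c(1-r).
\end{equation}
In particular $0<m<1$ there. Also $2q\le1-2\zeta(1+m\xi)$ and $m/U_3=m(1-m)/J\le1/(4J)$. Thus \eqref{e:star} implies
\begin{equation}\label{e:J}
J-\frac1{32J}<1-2\zeta(1+m\xi).
\end{equation}

\noindent{\bf Case 1.} Let $\theta(\bar s)\ge0$. As $\theta$ increases where $v\le0$, we have $U'\ge c(s-\bar s)$ on $[\bar s,s_2]$. Hence $0\le U\le U_3$ on $[\bar s,s_3]$. With $\delta=s_2-\bar s$,
\[
\frac14=\int_{\bar s}^{s_2}\frac Us\,ds\le\frac13\Big(U_3\delta-\frac{c\delta^3}3\Big)\le\frac{2U_3^{3/2}}{9\sqrt c}.
\]
So $U_3>3/4$, and $\lambda=(\zeta+\frac14)/U_3\le1$. Since $r\le e^{-\lambda}$, we have $1-r\ge(1-e^{-1})\lambda$. Then \eqref{e:kz} gives $J\ge0.307(1+\frac1{4\zeta})\ge0.46$. Consequently $J+2\zeta\ge1.09>1+\frac1{32J}$, contrary to \eqref{e:J}.

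\smallskip
\noindent{\bf Case 2.} Let $\theta(\bar s)<0$, that is, $m(\bar s)>1$. The function $s^2m$ is nondecreasing, since $v\ge-1$. Hence $m\ge\bar s^2/s^2$ and $\theta\le2(s-\bar s)$ for $s\ge\bar s$. By \eqref{e:kz},
\begin{equation}\label{e:zm}
\zeta\ge\frac c{1+\sqrt m}\ge\frac c2\qquad\text{at }s_3 .
\end{equation}
On $[s_2,s_3]$ let $z=-\eta$. There $U'\ge(s-\bar s)(c-2z)$, and $z\le U(s-s_2)/3$ because $U$ increases. Thus $U^2\,dU/dz=sUU'\ge9z(c-2z)$ for $z\le c/2$. Integration gives $U_3^3\ge9c^3/8>1/8$. Since $r\le e^{-\zeta/U_3}$, \eqref{e:kz} now yields
\[
J\ge c\,\frac{1-e^{-2\zeta}}{2\zeta}.
\]
If $\zeta\ge2/5$, then $J\ge0.307$, and the left side of \eqref{e:J} exceeds $1/5\ge1-2\zeta$. If $\zeta\le2/5$, then $J>1/3$, and the left side exceeds $0.239$. However, $\xi>0.74$ and $1+0.74m\ge0.789(1+\sqrt m)$, so by \eqref{e:zm} the right side is at most $1-1.578c<0.233$. Both alternatives are impossible.
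\end{proof}

\begin{lemma}\label{l:compact}
For each $\beta_1$ the set $\mathcal K\cap\{\beta\le\beta_1\}$ is compact. The function $s_1$, extended by the value $3$ outside $\mathcal K$, is continuous on $\{A\ge0\}$.
\end{lemma}
\begin{proof}
On this set $3\le s_1<\beta\le\beta_1$. At points $s\ge s_1$ where $m\le1/2$, \eqref{e:star} bounds $U$ and $U'$. Since
\[
0\le\theta(1+v)=U'+\frac{\beta-E}2-\frac1{4s},
\]
we have $E\le C$ and $1+v\le C/s$ at such points, with $C=C(\beta_1)$. By continuity from infinity, $m<1/2$ on a half-line that depends only on $\beta_1$. Integrating $(sE)'=(1+v)E$ on it bounds $A$.

On $[s_1,\infty)$ we have $sE\le A$, and the equation for $G$ is linear. So a limit of such solutions exists down to the limit of the points $s_1$, and $v$ vanishes there. Thus $\mathcal K$ is closed. The continuity of $s_1$ follows from $U(s_1)>0$.
\end{proof}

\section{Exclusion of critical points}\label{s:crit}
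Call $(\beta,A)\in\mathcal K$ \emph{admissible} if the outer solution reaches $s=3$ and $U\ge0$ on $[3,s_1]$. Let $\cZ$ be the set of admissible parameters for which
\[
g(0)=0,\qquad h_0:=h(0)\ge0 .
\]
This section is devoted to the following a priori statement.

\begin{proposition}\label{p:strict}
If $(\beta,A)\in\cZ$, then $A>0$, $s_1>3$ and $U>0$ on $[3,s_1]$.
\end{proposition}

At a zero of $U$, the condition at the origin bounds $F$ from above and the condition at infinity bounds it from below. We show that the two bounds conflict.

\subsection{Estimates from the origin}
Let
\[
g_1+ig_2=\int_0^se^{i(s-\sigma)}\sqrt{2\sigma}\,d\sigma=\sum_{j\ge0}\frac{i^jy^{2j+3}}{(2j+3)!!}.
\]
Then $g_2'=g_1$ and $g_1'=y-g_2$. The series gives
\begin{equation}\label{e:num}
\begin{aligned}
g_1(3)&=1.389\ldots,&\qquad g_2(3)&=3.255\ldots,\\
g_1(5)&=-0.792\ldots,&\qquad g_2(5)&=3.789\ldots.
\end{aligned}
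\end{equation}
The function $f=3g_1-g_2$ solves $f''+f=(3-2s)/y$ with zero data, so it is positive on $(0,3/2]$. Since $f(3)>0$, the maximum principle shows that it is positive on $[3/2,3]$. Similarly $g_1>0$ on $(0,3]$. As $f\sim y^3$ at $0$, there is $\delta_0>0$ with
\begin{equation}\label{e:free}
\beta g_1-g_2\ge\delta_0y^3\qquad(0<s\le3,\ \beta\ge3).
\end{equation}

\begin{lemma}\label{l:origin}
Let $(\beta,A)\in\cZ$.
\begin{enumerate}
\item[(a)] We have $g>0$ on $(0,3]$.
\item[(b)] If $s_1\ge5$, then
\begin{equation}\label{e:five}
E(5)\ge0.3h_0+0.25\beta+1.19+v(5).
\end{equation}
If in addition $\eta(5)\ge1$, then
\begin{equation}\label{e:five2}
E(5)\ge0.282\beta+1.35+1.12v(5).
\end{equation}
\item[(c)] Suppose $U=0$ at a point $s\in[3,\min(5,s_1)]$. Put $d=y-\sqrt6\in[0,0.7128]$ and $b=(y^3-6\sqrt6)/3$. Then, at that point,
\begin{equation}\label{e:mass}
y\theta+\Big(b+\frac1y\Big)\eta+(1.6-2d)F\le3.57+10.67d .
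\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The function $W=yE$ is nondecreasing on $[0,s_1]$, $W(0)=0$, and
\begin{equation}\label{e:duh}
g=h_0\sin s+\beta g_1-g_2+\int_0^s\cos(s-\sigma)W(\sigma)\,d\sigma .
\end{equation}
The integral equals $\int_0^s\sin(s-\sigma)\,dW$, so it is nonnegative for $s\le3$. Now (a) follows from \eqref{e:free}.

Take $s=5$. On $[0,5-\pi/2]$ the cosine is first positive and then negative, and has negative integral. So this interval contributes at most $0$. The remaining interval contributes at most $W(5)=\sqrt{10}E(5)$. If $\eta(5)\ge1$, then $sW'=\eta W\ge W$ on $[3,5]$, and this bound improves by the factor $\int_0^{\pi/2}(1-\sigma/5)\cos\sigma\,d\sigma<0.886$. Together with \eqref{e:num} and $\sin5<-0.95$, this proves (b).

In (c) we have $g'=v/y$. By \eqref{e:gh}, \eqref{e:duh} and the monotonicity of $v$ on $[3,s]$,
\[
y(\beta+E)=\frac vy-h_0+\int_0^s(g+y)\ge\frac vy+3.25\beta+1.38+(1+v)b .
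\]
Insert $\beta=s+2F+\frac1{4s}$ and $E=s-\theta-\frac1{4s}$. Using $y<3.25$, we find
\[
y\theta+\Big(b+\frac1y\Big)\eta+(6.5-2y)F\le\frac56y^3-1.625y^2+1.07 .
\]
The right side is convex on $[\sqrt6,\sqrt{10}]$. Bounding it by its chord, and recalling that $F>0$, gives \eqref{e:mass}.
\end{proof}

\subsection{Estimates from infinity}
Consider an admissible solution and a point of $[3,\bar s]$ where $U'\ge0$. There $Y\ge F>0$, so $0<k<1$. We record upper bounds for $U''=q-kU$ at such a point. If $v\ge0$, then $U\ge0$, and the identity $m\eta=\eta-Y/s$ gives
\begin{equation}\label{e:acc}
U''\le q\le\min\Big\{1+\frac{37}{36}v,\ 1+\frac9{35}\Big(\frac{13}{24}+\frac Ys\Big)^2\Big\}.
\end{equation}
If $-1/4\le v\le0$, then $0.74\le q\le1$, and \eqref{e:star} gives $-U<1/(16q)$. In that case
\begin{equation}\label{e:acc2}
U''\le1.09 .
\end{equation}

\begin{lemma}\label{l:plateau}
Let $(\beta,A)$ be admissible, and suppose $U=U'=0$ at $s_*\in[3,s_1)$. Denote values at $s_*$ by a star, so that $Y_*=F_*>0$.
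\begin{enumerate}
\item[(a)] If $m_*\eta_*\ge1$, then $\eta_*\ge1+F_*/s_*$ and $F_*>1.45$. If also $s_*\ge5$, then $F_*>1.6$.
\item[(b)] If $m_*\eta_*<1$ and $v_*\le1$, then $F_*\ge0.877\,s_*^{1/3}(1+1/v_*)^{2/3}>2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The first claim follows from $\eta=m\eta+Y/s$. Put $\ell=F_*/c$. By Lemma \ref{l:beta}, $\bar s<s_*+\ell$. Let $(S,L,\bar q)$ be $(3,3,1.4)$ or $(5,3.3,1.3)$. It suffices to exclude the case $s_*\ge S$, $\ell\le L$.

We claim that in this case $U'\le\bar q(s-s_*)$ on $[s_*,\bar s]$. Indeed, at a point of equality $Y\le c\ell+(\bar q-c)(s-s_*)$. Hence $Y/s\le\bar qL/(S+L)$, and \eqref{e:acc}, \eqref{e:acc2} give $U''<\bar q$. This proves the claim. Integrating twice,
\[
\frac34+\frac{c\ell}{s_*}\le\eta_*-\frac14\le\bar q\int_0^\ell\frac{\sigma^2\,d\sigma}{2(s_*+\sigma)} .
\]
Dividing by $\ell$, we see that the inequality between the outer terms persists with $L$ in place of $\ell$. Multiplying by $s_*+L$, we see that it then persists with $S$ in place of $s_*$. For the first triple the left side exceeds $1.23$ and the right side is below $1.22$. For the second the corresponding bounds are $1.07$ and $1.06$. This is a contradiction.

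(b) On $[s_*,s_1]$ both $m$ and $\eta$ are nonincreasing. Hence
\[
k>0,\qquad k'\ge0,\qquad q\ge1,\qquad \theta'\ge1-vM\ge\frac1{2\eta_*}.
\]
The function $\frac12U'^2+\frac12kU^2-U$ vanishes at $s_*$ and equals $H(s_1)<0$ at $s_1$. Its derivative is $(q-1)U'+\frac12k'U^2$. Therefore $U'<0$ at some point $s_*+\ell\le s_1$. Let $D=\eta_*-\eta(s_*+\ell)\le v_*$. At that point $Y<F\le Y_*-c\ell$ and $\theta\ge\theta_*+\ell/(2\eta_*)$. It follows that
\[
Y_*D\ge\ell\big(c\eta_*+\tfrac14\big)\ge c\ell(1+v_*).
\]
Also $U''\le q\le1.02(1+v_*)$, so $D\le1.02(1+v_*)\ell^3/(6s_*)$. Eliminating $\ell$ and using $D\le v_*$ gives (b).
\end{proof}

\subsection{Proof of Proposition \ref{p:strict}}
If $A=0$, then $E\equiv0$ and the outer solution is
\begin{equation}\label{e:A0}
g(s)=-y+\int_0^\infty\Big(\frac{\beta}{(2s+2\sigma)^{1/2}}-\frac1{(2s+2\sigma)^{3/2}}\Big)\sin\sigma\,d\sigma .
\end{equation}
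Then $g(0)=\frac{\sqrt\pi}2(\beta-1)\ne0$, because $\beta>3$. So $A>0$ on $\cZ$. By Lemma \ref{l:origin}(a), $s_1>3$.

Suppose now that $U(s_*)=0$ for some $s_*\in[3,s_1)$. Then $U'(s_*)\ge0$, with equality if $s_*>3$. We distinguish four cases.

\smallskip
\noindent{\bf Case 1.} Let $s_*=3$. By \eqref{e:mass},
\[
\sqrt6\,\theta_*+\eta_*/\sqrt6+1.6F_*\le3.57 .
\]
As $\theta_*\eta_*\ge F_*$, we get $2\sqrt{F_*}+1.6F_*\le3.57$, so $F_*<0.99$. Thus $\ell=F_*/c<2.04$. Since $\eta_*\ge1/2$, also $\theta_*\le1.375-0.317\ell$. By \eqref{e:acc} and \eqref{e:acc2},
\[
U'\le\theta_*\eta_*-c\ell+(1.03\eta_*+0.6)(s-3)\qquad\text{on }[3,\bar s]\subset[3,3+\ell].
\]
Integrating twice, we obtain
\[
\eta_*-\frac14\le\frac{\theta_*\eta_*-c\ell}{6}\,\ell^2+\frac{1.03\eta_*+0.6}{18}\,\ell^3\le0.24\ell^2\eta_*-0.047\ell^3 .
\]
Since $0.24\ell^2<1$ and $\eta_*\ge1/2$, this forces $\frac14\le0.12\ell^2-0.047\ell^3$. The right side never exceeds $0.12$, a contradiction.

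\smallskip
\noindent{\bf Case 2.} Let $3<s_*\le5$. We claim that either $F_*\ge2$, or else $F_*\ge1.45$ and $\eta_*\ge1.29$. This follows from Lemma \ref{l:plateau}, unless $m_*\eta_*<1$ and $v_*>1$. In that event $F_*=s_*(\eta_*-m_*\eta_*)>3/2$ and $\eta_*>3/2$.

We have $b\ge6d+2.449d^2$ and $by\ge14.69d+12d^2+3.26d^3$. Hence, for $0\le d\le0.7128$,
\[
\sqrt{1+by}\ge1+4.5d,\qquad\sqrt{1+by/2}\ge1+3d .
\]
Recall that $\theta_*\eta_*=F_*$. In the first alternative, the left side of \eqref{e:mass} is at least
\[
2\sqrt{2(1+by)}+2(1.6-2d)\ge6+8.7d .
\]
In the second, it is at least
\[
2\sqrt{1.45(1+by/2)}+0.645b+1.45(1.6-2d)\ge4.72+8.19d+1.57d^2 .
\]
Both bounds exceed $3.57+10.67d$, a contradiction.

\smallskip
Before the last two cases we derive a consequence of \eqref{e:five2}.

\emph{Claim.} If $F\ge1.6$ and $\varepsilon:=\eta-1\ge1.6/\sigma$ at a point $\sigma\in[5,s_1]$, then at that point
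\begin{equation}\label{e:claim}
1.12\varepsilon+\frac Y{1+\varepsilon}+0.56(F-1.6)<1.43 .
\end{equation}
Indeed, write $\sigma=5r^2$ with $r\ge1$. We have $\beta\ge5r^2+2F$, and $v\ge\frac12+\varepsilon$ on $[5,\sigma]$. Therefore
\begin{align*}
5r^2-\frac Y{1+\varepsilon}&\ge E(\sigma)\ge E(5)\,r^{1+2\varepsilon}\\
&\ge(1.41r^3+2.81r)(1+2\varepsilon\log r)+0.56(F-1.6)+1.12\varepsilon .
\end{align*}
Now $1.41r^3+2.81r\ge3.98r^2$ and $\varepsilon r^2\ge0.32$. So the left side of \eqref{e:claim} is at most
\[
f(r)=5r^2-1.41r^3-2.81r-2.54\log r .
\]
The derivative of $f$ is concave, equals $0.42$ at $1$, lies in $(0,0.08)$ at $1.8$, and is negative at $1.82$. Since $f(1.8)<1.427$, the claim follows.

\smallskip
\noindent{\bf Case 3.} Let $s_*>5$ and $\eta_*\ge1+1.6/s_*$. Then $Y_*=F_*>1.6$. This follows from Lemma \ref{l:plateau}(a) if $m_*\eta_*\ge1$, and from $Y=s(\eta-m\eta)$ otherwise. At $\sigma=s_*$ the left side of \eqref{e:claim} is thus at least $2\sqrt{1.12\cdot1.6}-1.12>1.55$, a contradiction.

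\smallskip
\noindent{\bf Case 4.} Let $s_*>5$ and $\eta_*<1+1.6/s_*$. Then $v_*<0.82$, and $m_*\eta_*<1$ by Lemma \ref{l:plateau}(a). Part (b) gives
\begin{equation}\label{e:Fbig}
F_*\ge2.55,\qquad F_*^3\ge2.69\,s_*/v_* .
\end{equation}
Let $\sigma\in[5,s_*)$ be minimal such that $\eta<1+1.6/s$ on $(\sigma,s_*]$. On this interval $v\le0.82$ and $q\le1.83$.

Take $s\in[\sigma,s_*]$ such that $Y\ge0$ on $[s,s_*]$. Then $U''\le1.83$ there. Put $\delta=\max(0,-U'(s))/1.83$. Since $U'(s_*)=0$, we have $s+\delta\le s_*$. Since $U\ge0$, integrating twice on $[s,s+\delta]$ gives
\[
0.82-v_*\ge1.83\,\delta^3/(6s_*).
\]
By \eqref{e:Fbig} and $v_*(0.82-v_*)\le0.41^2$, we get $\delta\le0.59F_*$. Also $F(s)\ge F_*+c\delta$ and $Y(s)\ge F(s)-1.83\delta$. Hence, at $s$,
\begin{equation}\label{e:YF}
F\ge2.55,\qquad Y\ge0.207F_*\ge0.52,\qquad Y+0.56F\ge0.927F_*\ge2.36 .
\end{equation}
By continuity $Y$ stays positive, and \eqref{e:YF} holds down to $s=\sigma$.

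Suppose first that $\eta(\sigma)=1+1.6/\sigma$. The left side of \eqref{e:claim} is then at least $\min(Y,1.12)+0.56(F-1.6)\ge1.46$, a contradiction. Otherwise $\sigma=5$. There $E=4.95-\theta$ and $\beta\ge5+2F$, so \eqref{e:five} gives
\[
2\sqrt Y+F/2\le\theta+\eta+F/2\le3.01 .
\]
But \eqref{e:YF} implies $2\sqrt Y+F/2>3.06$: use the first inequality if $Y\ge0.8$, and the other two if $Y\le0.8$. This completes the proof.\qed

\section{Existence of the self-similar profile}\label{s:profile}
\subsection{Large values of $\beta$}
For large $\beta$ the function $E$ drops abruptly inside the shell $s=s_1$, and the shooting map can be computed.

\begin{lemma}\label{l:large}
The following holds for all sufficiently large $\beta$.
\begin{enumerate}
\item[(a)] Let $(\beta,A)\in\mathcal K$ and $s_1\le6$. Then the outer solution reaches $s=3$, $B:=-h(s_1)>0$, and
\[
\cG_0(\beta,A)=B\big(\sin s_1-i\cos s_1+o(1)\big)\quad\text{as }\beta\to\infty,
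\]
uniformly in $A$. If $s_1\le4$, then $U>0$ on $[3,s_1]$.
\item[(b)] If $(\beta,A)\in\cZ$, then $3<s_1<4$ and $h_0>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $g'(s_1)<0$. To the left of $s_1$, \eqref{e:gh} gives $g''+g>0$ as long as $g\ge0$. By Duhamel's formula, $g>0$ within distance $\pi$ to the left of $s_1$, and $g'<0$ within distance $\pi/2$. Hence the solution reaches $s=3$, the last assertion holds, and $W=yE$ is nondecreasing on $[0,s_1]$. Moreover $W(s_1)<B$, since $g'(s_1)<0$.

Fix $R>6$. On $[s_1,R]$ we have $g\le0$, so $h\ge-B-C_R$. Thus
\[
0\ge g(R)\ge-(B+C_R)(R-s_1)+\beta\int_{s_1}^Ry\,ds .
\]
As $R$ is arbitrary, $B/\beta\to\infty$.

Fix a small $\delta>0$, and suppose that $W(s_1-2\delta)\ge\delta B$ along a sequence $\beta\to\infty$. On $[s_1-2\delta,s_1]$ we then have
\[
g''=(\beta+E)/y-y+(M-1)g\gtrsim_\delta B .
\]
So $g\gtrsim_\delta B$ on $[s_1-2\delta,s_1-\delta]$. Across this interval $E$ grows by a factor that tends to infinity, contrary to $W(s_1)<B$. Therefore $\int_0^{s_1}W=o(B)$, and
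\[
G(0)=e^{is_1}G(s_1)-\int_0^{s_1}e^{is}y(\beta-i+E)\,ds=-iBe^{is_1}+o(B).
\]

(b) By (a) it suffices to exclude $s_1\ge6$. In that case \eqref{e:five} gives $h_0+\beta\lesssim E(5)$, so $|G|\lesssim E(5)$ on $[0,5]$. As $v$ is nonincreasing, $v$ and $|h|$ are $O(E(5))$ on $[5,6]$. Since $g'(6)\le v(6)/\sqrt{12}$, the first equation in \eqref{e:gh} gives $E(6)\lesssim E(5)$. Hence $v(11/2)\lesssim1$. On the other hand, $\theta<0$ on $[5,6]$ by \eqref{e:five}. So $U'\le-F\le-(\beta-7)/2$ there. As $U(6)\ge0$ and $v(6)\ge0$, we get $v(11/2)\gtrsim\beta$, a contradiction.
\end{proof}

\subsection{The degree}
Fix $\beta_1$ so large that, for $\beta\ge\beta_1-1$, Lemma \ref{l:large} holds with an error $o(1)$ below $1/10$, and $s_1>4$ when $A=0$. The latter is possible because the coefficient of $\beta$ in \eqref{e:A0} is positive. Let
\[
\cD=\{(\beta,A)\in\mathcal K:\ \beta<\beta_1,\ A>0,\ s_1>3,\ U>0\text{ on }[3,s_1]\}.
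\]
By Lemma \ref{l:compact}, $\cD$ is open and bounded. Its closure consists of admissible parameters, because $sE\le A$ on $[3,\infty)$ for parameters in $\cD$.

\begin{proposition}\label{p:degree}
The map $\cG_0$ does not vanish on $\partial\cD$, and $\deg(\cG_0,\cD,0)=\pm1$.
\end{proposition}
\begin{proof}
For $N\ge0$ consider
\[
\cG^N=\big(g(0),\ h(0)-N(\beta_1-\beta)\big),\qquad \cG^0=\cG_0 .
\]
Every zero of $\cG^N$ in $\overline\cD$ belongs to $\cZ$. By Proposition \ref{p:strict}, a zero on $\partial\cD$ would have $\beta=\beta_1$, and hence $h_0=0$. This is excluded by Lemma \ref{l:large}(b). So the degree is defined and independent of $N$.

By Lemma \ref{l:large}, for large $N$ all zeros lie in
\[
\cD_1=\{\beta_1-1<\beta<\beta_1,\ 3<s_1<4\}\subset\cD .
\]
On $\overline\cD_1$, the first component of $\cG^N$ is positive where $s_1=3$ and negative where $s_1=4$. The second is positive where $\beta=\beta_1$ and negative where $\beta=\beta_1-1$. Hence $\cG^N$ has the same degree on $\cD_1$ as the map
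\[
(\beta,A)\mapsto\big(\tfrac72-s_1,\ \beta-\beta_1+\tfrac12\big).
\]
By Lemma \ref{l:compact}, this map is continuous on a rectangle $[\beta_1-1,\beta_1]\times[0,A_1]$ containing $\cD_1$, with $s_1=3$ on $A=A_1$. It has no zeros outside $\cD_1$. Since $s_1>4$ on $A=0$, its components have opposite signs on opposite sides of the rectangle. Its degree is therefore $\pm1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:profile}}\label{ss:proof}
For small $a>0$ the map $\cG_a$ is defined on the compact set $\overline\cD$ and is uniformly close to $\cG_0$. By Proposition \ref{p:degree} it has a zero in $\cD$. There $\beta>3$ and $A>0$.

At this zero $|G|\le Cs$ on $(0,3]$, with $C$ independent of $a$. Thus $|aG^2/y^3|\le Cay$, and the projection in \eqref{e:mod} is inactive. Duhamel's formula and \eqref{e:free} now give
\[
|G|\le Cy^3,\qquad g\ge\beta g_1-g_2-Cay^3>0\qquad\text{on }(0,3].
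\]
So the unmodified system \eqref{e:GE} holds on $(0,\infty)$.

Define $Z$ by $\partial_yZ=G/y^2$ and $e^{2\Re Z}=E$. Then $Z\in C^1(\R^3)$. The corresponding $Q$ has no zeros and solves \eqref{e:Q}, so it is smooth by elliptic regularity. Its behavior at infinity follows from \eqref{e:outer}.\qed

\section{Blowup for NLS with rotation}\label{s:blowup}
Let $p$ be odd and as large as Theorem \ref{t:profile} requires. We use the backward time $\tau=T-t$ and set
\[
S(\tau,x)=\tau^{-(a+i\omega)/2}Q(x/\sqrt\tau),\qquad\rho=(\tau+|x|^2)^{1/2},\qquad x\in\R^3 .
\]
The function $S$ solves the standard defocusing NLS. It is smooth and has no zeros on $\{\tau\ge0,\ \rho>0\}$.

\subsection{The linearized operator}
Linearization in the form $S(1+w)$ leads to
\[
\cL w=-iw_\tau+\tfrac12\Delta w+S^{-1}\nabla S\cdot\nabla w-(p-1)|S|^{p-1}\Re w .
\]
Let $\cP_j$ be the span of the functions
\[
(\log\rho)^N\,P(x)\,f(\tau,|x|^2),\qquad N=0,1,\dots,
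\]
where $P$ is a homogeneous polynomial of some degree $l$, and $f$ is smooth on $[0,\infty)^2\setminus\{0\}$ and homogeneous of degree $(j-l)/2$. Clearly $\cP_j\cP_{j'}\subset\cP_{j+j'}$, $L_\Omega\cP_j\subset\cP_j$ and $|S|^{p-1}\in\cP_{-2}$.

\begin{lemma}\label{l:onto}
The map $\cL:\cP_j\to\cP_{j-2}$ is onto.
\end{lemma}
\begin{proof}
We may take $P$ real and harmonic. Regard $\cL$ as a real $2\times2$ system, in which $i$ acts as the rotation matrix $\mathsf J$, and complexify it. Let $Pf\in\cP_{j-2}$. For $\mu\in\C$ we solve
\[
\cL w_\mu=\rho^{\mu-j}Pf,\qquad w_\mu=P\tau^\nu\varphi(s),\qquad \nu=\frac{\mu-l}2,\quad s=\frac{|x|^2}{2\tau}.
\]
This is the o.d.e.
\[
s\varphi''+\big(l+\tfrac32+s\mathsf J+2asZ'\big)\varphi'+(alZ'-\nu\mathsf J)\varphi-E\,\Re\varphi=f_\mu ,
\]
where $Z'$ and $\Re$ act as real matrices. The function $f_\mu$ is smooth on $[0,\infty)$, and $s^{1-\nu}f_\mu$ is smooth at infinity.

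The solutions that are smooth at the regular singular point $s=0$ are parametrized by $\varphi(0)\in\C^2$. At infinity, Lemma \ref{l:infty} applies to $\phi=s^{-\nu}\varphi$ and $\chi=s\phi'$, with $\Lambda=-\mathsf J$. So the solutions with $\phi$ smooth at infinity are parametrized by $\phi(\infty)\in\C^2$. Matching the two families at $s=1$ is a $4\times4$ linear system whose coefficients are entire in $\mu$.

Its determinant is nonzero for large negative $\mu$. Otherwise there is a nontrivial real solution $w$ of the homogeneous system. Then $z=Sw$ belongs to $H^2$ for $\tau>0$ and solves the linearized NLS, so $|\partial_\tau\norm z_2|\le C\tau^{-1}\norm z_2$ with $C$ independent of $\mu$. By scaling, however, $\norm z_2$ is a multiple of $\tau^{(\mu-a)/2+3/4}$.

Thus $w_\mu$ is meromorphic in $\mu$. The residue of $N!\,(\mu-j)^{-N-1}w_\mu$ at $\mu=j$ lies in $\cP_j$, and $\cL$ maps it to $(\log\rho)^NPf$.
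\end{proof}

\subsection{An approximate solution}
If $n\ge4$, let $r=(x_3^2+\dots+x_n^2)^{1/2}$ and look for
\[
u=r^{-(n-3)/2}\psi(\tau,x_1,x_2,r-1),
\]
with $\psi$ supported in the ball of radius $1/2$ of $\R^3$. If $n=3$, let $u=\psi$. In both cases \eqref{e:nls} becomes
\begin{equation}\label{e:red}
-i\psi_\tau=-\tfrac12\Delta\psi+\widetilde V\psi+\kappa|\psi|^{p-1}\psi+L_\Omega\psi ,
\end{equation}
where $\widetilde V$ and $\kappa$ are smooth on the unit ball and $\kappa(0)=1$. Indeed, for $n\ge4$ we have $\widetilde V=V+(n-3)(n-5)/(8r^2)$ and $\kappa=r^{-(n-3)(p-1)/2}$.

With $\psi=S(1+w)$, equation \eqref{e:red} reads
\begin{align*}
\cL w={}&\widetilde V(1+w)+L_\Omega w\\
&+|S|^{p-1}\big(\kappa|1+w|^{p-1}(1+w)-1-w-(p-1)\Re w\big).
\end{align*}
Insert the Taylor series of $\widetilde V$ and $\kappa$, and a formal series $w=\sum_{j\ge1}w_j$ with $w_j\in\cP_j$. The part of the right side in $\cP_{j-2}$ involves only $w_1,\dots,w_{j-1}$. So Lemma \ref{l:onto} provides all the $w_j$.

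Sum this series asymptotically in $\rho$ by Borel's lemma, and cut off $S(1+w)$ in $x$. The resulting error in \eqref{e:red} is smooth on $[0,1]\times\R^3$ and vanishes to infinite order at $(0,0)$. Next add a series $\sum_{j\ge1}\tau^jz_j(x)$, chosen recursively to cancel the Taylor coefficients of the error at $\tau=0$. Each $z_j$ is smooth, supported in the same ball, and flat at $x=0$, because all derivatives of $S(1+w)$ are bounded by powers of $\rho^{-1}$. A Borel sum of this series is smooth and flat at $(0,0)$.

Returning to $\R^n$, we have obtained a compactly supported function $u_*$ such that, for $0<\tau\le1$,
\begin{equation}\label{e:app}
\norm{\partial_x^\alpha u_*}_\infty\le C_\alpha\tau^{-(a+|\alpha|)/2},\qquad\norm{\partial^\alpha_x\mathcal R}_\infty\le C_{\alpha,N}\,\tau^N\quad\text{for all }\alpha,N.
\end{equation}
Here $\mathcal R$ is the error of $u_*$ in \eqref{e:nls}. Since $w\to0$ as $\rho\to0$, the function $u_*$ has the asymptotic behavior asserted in Theorem \ref{t:blowup}, and $\tau^{a/2}\norm{u_*}_\infty\to\norm Q_\infty$.

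\subsection{Proof of Theorem \ref{t:blowup}}
For $\varepsilon>0$, let $u_*+z^\varepsilon$ be the local solution of \eqref{e:nls} for $\tau\ge\varepsilon$ with $z^\varepsilon(\varepsilon)=0$. Define
\[
\norm z_{(l)}=\sum_{|\alpha|+|\alpha'|\le l}\tau^{(|\alpha|+|\alpha'|)/2}\norm{x^{\alpha'}\partial^\alpha z}_2 .
\]
The linear part of \eqref{e:nls} is self-adjoint, and it is quadratic in $(x,\nabla)$. Its commutator with $x^{\alpha'}\partial^\alpha$ thus has total order at most $|\alpha|+|\alpha'|$. The nonlinearity is a polynomial. As long as $\norm{z^\varepsilon}_\infty\le1$, Moser's inequality and \eqref{e:app} therefore give
\[
\frac d{d\tau}\norm{z^\varepsilon}_{(l)}\le\frac{C_l}\tau\norm{z^\varepsilon}_{(l)}+C_{l,N}\,\tau^N .
\]
For $N>C_l$ it follows that $\norm{z^\varepsilon}_{(l)}\le C_{l,N}\tau^{N+1}$, uniformly in $\varepsilon$.

Fix one $l>n/2$ and one large $N$. By Sobolev embedding, the assumption $\norm{z^\varepsilon}_\infty\le1$ persists on $[\varepsilon,T]$ for some $T>0$ independent of $\varepsilon$. The estimates then hold on this interval for all $l$ and $N$. By compactness, a subsequence converges as $\varepsilon\to0$. The limit $u=u_*+z$ solves \eqref{e:nls} for $0<\tau\le T$, and $z=O(\tau^N)$ in $\mathcal S(\R^n)$ for every $N$. Taking $u_0$ to be its value at $\tau=T$ proves the theorem.\qed

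\section{Concluding remarks}

1. For $n=3$, Section \ref{s:blowup} uses no symmetry of $V$. Theorem \ref{t:blowup} therefore also holds for anisotropic harmonic traps, at any speed of rotation. The same construction gives smooth blowup solutions of the standard defocusing NLS on $\mathbb T^3$, and hence on $\mathbb T^n$ for all $n\ge3$.

2. The number $p_0$ comes from a continuity argument and is not explicit. Our result says nothing about moderate supercritical powers such as $p=7$ on $\R^3$. It would be interesting to find the smallest power for which blowup occurs.

3. We have not addressed the uniqueness or the stability of the profile. The construction in Section \ref{s:blowup} needs no spectral information, and it does not decide whether the set of blowup data has interior points.

\end{document}
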